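\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Larsen alternative for quantum groups and subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $2$-supertransitive subfactor without property (T) has the standard invariant either of Temperley-Lieb or of the unitary group $U_n$. We also treat any irreducible subfactor of index $\delta^2$ whose bimodules at depth two have dimension at least $5\delta$. Here the only further exceptions to property (T) come from $O_n$, $SO_n$ and $Sp_n$. For compact quantum groups this gives a noncommutative form of Larsen's alternative. The ingredients are: (1) harmonic derivations, which replace the Lie algebra, (2) some positivity inequalities which are sharp for the classical groups, and (3) the Doplicher-Roberts theorem.
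\end{abstract}

\maketitle

\section*{Introduction}

The orthogonal group $O_n$ has a free version $O_n^+$, due to Wang \cite{wan}, and a half-liberated version $O_n^*$ lying between the two \cite{bsp}. Banica, Bichon, Collins and Curran proved in \cite{bbcc} that the inclusion $O_n\subset O_n^*$ is maximal, and asked what else lies between $O_n$ and $O_n^+$. Their proof passes to projective versions, where $PO_n^*\simeq PU_n$ by \cite{bve}, and then uses Lie algebras. This method stops as soon as the projective version is noncommutative. See \cite{ban}, \cite{mcc} for later partial results on such maximality questions.

For classical groups, maximality statements of this kind follow from a stronger principle, in which no subgroup is given in advance. This is Larsen's alternative \cite{kat}: a closed subgroup $G\subset U_n$ with $\int_G|\Tr|^4=2$ either is finite modulo scalars, or contains $SU_n$. There are similar statements for $O_n$ and $Sp_n$. Thus a single moment recognizes the classical groups.

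In this paper we prove the quantum version of this principle. Finiteness has to be replaced by property (T), and the free quantum groups have to be added to the list. We show that nothing else appears.

The natural setting is that of subfactors. Let $X$ be an irreducible bimodule of finite dimension $\delta>1$, or an irreducible representation of a compact quantum group. Its standard invariant $\mathcal P$ consists of the algebras $\End(X\otimes\bar X\otimes X\otimes\cdots)$, and contains the Temperley-Lieb invariant $TL$. For an irreducible group $K\subset U_n$ we write $\mathcal P(K)$ for the invariant of $X=\mathbb C^n$. One calls $\mathcal P$ \emph{$2$-supertransitive} when $\dim\End(X\otimes\bar X)=2$. This is Larsen's moment condition.

\begin{thmA}
If $\mathcal P$ is $2$-supertransitive, then $\mathcal P$ has property (T), or $\mathcal P=TL$, or $\mathcal P\simeq\mathcal P(U_n)$ with $n=\delta$.
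\end{thmA}

The second theorem makes no assumption on the number of summands.

\begin{thmB}
Assume that every nontrivial irreducible summand of $X\otimes\bar X$ and of $\bar X\otimes X$ has dimension at least $5\delta$. Then $\mathcal P$ has property (T), or $\mathcal P=TL$, or $\mathcal P\simeq\mathcal P(K)$ with $n=\delta$ and $K$ one of $U_n$, $O_n$, $SO_n$, $Sp_n$.
\end{thmB}

We do not know the best constant in Theorem B. It is larger than $26/9$, because $27\otimes\overline{27}=1+78+650$ for $E_6$. We also make no attempt to classify the invariants with property (T), which include all those of finite depth.

The theorems can be read in two ways. First, they recognize the classical groups. Earlier recognition theorems assume the whole fusion rules \cite{kwe}, or that $\mathcal P$ is singly generated with a small $3$-box space \cite{bjl}, or a small index \cite{jms}. Here the index is arbitrary, and nothing is assumed about the higher intertwiner spaces. For instance, the $\mathcal P(U_n)$ are the only amenable $2$-supertransitive invariants of infinite depth.

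Second, they give criteria for property (T) which involve only dimensions. Apart from $TL$, every $2$-supertransitive invariant whose index is not a perfect square has property (T). Property (T) was previously established for specific families: by Arano for $q$-deformations \cite{ar1}, \cite{ar2}, and by Vaes and Valvekens for triangle presentations \cite{vva}, using a version of the spectral criterion of \.Zuk \cite{zuk}.

The proof starts from a harmonic cocycle, which exists when property (T) fails. For groups this is a standard tool, see \cite{sha}, and cocycles on tensor categories were introduced in \cite{psv}. We let the cocycle act on the first box space which is larger than Temperley-Lieb. Many inner products are then forced, as in Jones' work on quadratic tangles \cite{jon}. The new point is that the resulting inequalities can only hold as equalities, and that the equalities produce a symmetric braiding.

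The plan is as follows. Section 1 constructs the cocycle, and Section 2 derives the inequalities. Sections 3 and 4 solve them, in the situations of Theorems A and B respectively. Section 5 contains the proofs of the two theorems and their consequences for quantum groups.

\section{Harmonic derivations}

Let $\mathcal C$ be the rigid $C^*$-$2$-category with two objects generated by $X$. We refer to its $1$-morphisms simply as objects. Let $X_k=X\otimes\bar X\otimes\cdots$, with $k$ factors, and $P_k=\End(X_k)$. Let $\mathcal C_0$ be the tensor category generated by $X\otimes\bar X$. If $X=u$ is a representation of a compact quantum group $G$, then $\mathcal C_0=\Rep(PG)$. We write $d$ for the dimension, $\Tr$ for the spherical trace, and $\langle x,y\rangle=\Tr(y^*x)$.

An ind-object is a possibly infinite orthogonal sum of simple objects. A \emph{half-braiding} is a pair $W=(W_0,W_1)$ of ind-objects, one in each corner of $\mathcal C$, with natural unitaries
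$$\beta_Y:Y\otimes W\to W\otimes Y,\qquad \beta_{Y\otimes Y'}=(\beta_Y\otimes1)(1\otimes\beta_{Y'}).$$
The index of $W$ is determined by its position. We often omit factors $1_W\otimes$ in compositions.

We use the following facts from \cite{ny1}, \cite{ny2}, \cite{pva}. A half-braiding gives a $*$-representation of the fusion algebra of $\mathcal C_0$ on $\Hom(1,W_0)$, by
$$[Y]\zeta=(1\otimes\Tr_Y)\big(\beta_Y(1\otimes\zeta)\big).$$
Half-braidings of $\mathcal C_0$ extend to $\mathcal C$. These representations define a completion $C^*(\mathcal C_0)$, and each of its states is a vector state in one of them. Finally, $\mathcal P$ has property (T) in the sense of Popa \cite{pop} if and only if $C^*(\mathcal C_0)$ contains a projection $p\ne0$ with $[Y]p=d(Y)p$ for all $Y$.

\begin{definition}\label{def}
A harmonic derivation is a half-braiding $W$ together with natural morphisms $\eta_Y:Y\to W\otimes Y$ such that:
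\begin{enumerate}
\item $\eta_{Y\otimes Y'}=\eta_Y\otimes1+(\beta_Y\otimes1)(1\otimes\eta_{Y'})$.
\item $(\eta_Y\otimes1)^*(\beta_Y\otimes1)(1\otimes\eta_{Y'})$ is self-adjoint.
\item $\eta_X^*\eta_X=1$, and the partial traces $(1\otimes\Tr)\eta_X$ and $(1\otimes\Tr)\eta_{\bar X}$ vanish.
\end{enumerate}
\end{definition}

The basic example comes from an irreducible group $K\subset U_n$ whose image in $PU_n$ has Lie algebra $0\neq\mathfrak k\subset\mathfrak{su}_n$. Here $W=\mathfrak k_{\mathbb C}$, the half-braiding is the flip, and $\eta$ is a multiple of the infinitesimal action.

\begin{proposition}\label{exist}
If $\mathcal P$ does not have property (T), then there is a harmonic derivation.
\end{proposition}

\begin{proof}
Let $x=[X\otimes\bar X]$. By the equality case of Cauchy-Schwarz, $x\zeta=\delta^2\zeta$ implies $\beta_Y(1\otimes\zeta)=\zeta\otimes1$ for $Y=X\otimes\bar X$, and hence for all $Y\in\mathcal C_0$. So $\delta^2$ is not isolated in the spectrum of $x$, since otherwise its spectral projection would give property (T).

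Let $t^2<\delta^2$ be a spectral value, with $t>0$. Extending the corresponding character of $C^*(x)$ to a state, we get a half-braiding $Z$ and a unit vector $\zeta_0\in\Hom(1,Z_0)$ with $x\zeta_0=t^2\zeta_0$. We have $x=[X][\bar X]$ and $[\bar X]=[X]^*$, so $\zeta_1=t^{-1}[\bar X]\zeta_0$ is a unit vector with $[X]\zeta_1=t\zeta_0$.

Put $\Phi_Y=(\zeta^*\otimes1)\beta_Y(1\otimes\zeta)$. After replacing $(Z,\zeta)$ by its normalized direct sum with its conjugate, all the $\Phi_Y$ are self-adjoint. Now let
$$\eta_Y=\beta_Y(1\otimes\zeta)-\zeta\otimes1.$$
Then (1) holds. So does (2), the operator there being a real combination of $1$, $\Phi_Y\otimes1$, $1\otimes\Phi_{Y'}$ and $\Phi_{Y\otimes Y'}$. For $Y=X,\bar X$ we have $\eta_Y^*\eta_Y=2(1-t/\delta)$, while the partial trace of $\eta_Y$ has norm $\delta-t$.

Divide $\eta$ by $\sqrt{2(1-t/\delta)}$, and let $t\to\delta$ along a sequence. By (1), each $\eta_Y$ stays bounded. Define $W$ by taking, for each simple $U$, the Hilbert space ultraproduct of the multiplicity spaces $\Hom(U,Z)$. For fixed $U,Y$, the space $\Hom(U,Z\otimes Y)$ involves only finitely many of these multiplicity spaces. So $\beta$ and $\eta$ pass to the ultraproduct, and there (3) holds as well.
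\end{proof}

Bending one leg of $\eta_X$ and of $\eta_{\bar X}$ gives morphisms
$$\iota:X\otimes\bar X\to W_0,\qquad\iota_-:\bar X\otimes X\to W_1.$$
By (3) they vanish on the trivial summand. Let $W_0',W_1'$ be their ranges, which are objects of $\mathcal C$. Note that $\eta_X$ takes values in $W_0'\otimes X$.

\begin{definition}
The derivation is closed if $\beta_X$ maps $X\otimes W_1'$ into $W_0'\otimes X$, and $\beta_{\bar X}$ maps $\bar X\otimes W_0'$ into $W_1'\otimes\bar X$.
\end{definition}

\section{Basic inequalities}

In Sections 2--4 we fix a harmonic derivation, and we assume that $\delta\geq2$ and $\mathcal P\neq TL$. Let $m\geq2$ be the first integer with $P_m\neq TL_m$. Everything below also applies to $\bar X$. Data attached to $\bar X$ carry a subscript $-$, and data attached to $X$ carry a subscript $+$ or none.

Let $[k]$ be the quantum integers with $[2]=\delta$. Let $f_k$ be the Jones-Wenzl projection and $H_k\subset X_k$ its range. Then $d(H_k)=[k+1]$, and $H_k$ is simple for $k<m$. We put
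$$f=f_m,\qquad c=\frac1{\delta^2-1}\leq\frac13,\qquad\lambda=\frac{\delta[m+1]}{[m]}.$$
Since $[k+1]/[k]$ decreases, we have $c\lambda\leq1$. Note also that $\delta^2c^2=c(1+c)$.

The orthogonal complement $\mathcal N$ of $TL_m$ in $P_m$ is killed by every cap, and
$$\mathcal A:=\End(H_m)=\mathbb Cf\oplus\mathcal N.$$
On $\mathcal A$ we use the norm $\|x\|_2^2=\Tr(x^*x)/[m+1]$. The one-click rotation $\rho$ maps $\mathcal N_\mp$ unitarily onto $\mathcal N_\pm$, and $\rho(x)^*=\rho^{-1}(x^*)$. Let $b_k$ be the coefficient in $f$ of the identity diagram rotated by $k$ clicks. We need the standard values (see \cite{mor})
$$b_1=\frac{(-1)^{m-1}}{[m]},\qquad|b_2|=\frac{[2]}{[m][m-1]}.$$

The operators $\Psi_Y=\eta_Y^*\eta_Y$ are natural, so they act on each simple object $\alpha$ by a scalar $\psi(\alpha)$. Since $\eta$ vanishes on the trivial summand of $\alpha\otimes\bar\alpha$, we have $\psi(\bar\alpha)=\psi(\alpha)$. Let $\psi_k$ be the normalized trace of $\Psi$ on $H_k$.

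\begin{lemma}\label{rec}
We have $\psi_k-\psi_{k-1}=1+2C_k$, where $C_1=0$ and $[k+2]C_{k+1}=[k](1+C_k)$. Moreover:
\begin{enumerate}
\item $[k](1+C_k+C_{k+1})=\delta[k+1]C_{k+1}$.
\item The $C_k$ increase, with $C_2=c$ and $C_3=c(1+c)/(1-c)\geq c+2c^2$.
\item If $c\leq1/7$, then $C_k\leq c+\frac72c^2$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the trace of $\Psi$ on $H_k$ tensored with one more strand. The cross terms vanish by Definition \ref{def}(3), so
$$[k+2]\psi_{k+1}+[k]\psi_{k-1}=\delta[k+1](\psi_k+1).$$
Together with $\delta[k+1]=[k]+[k+2]$, this gives the recursion and (1). Since $[k]/[k+2]$ increases, we get (2). For $\delta>2$ the limit of $C_k$ is the positive root of $x(1+x)=c/(1-3c)$. For $c\leq1/7$, substituting $x=c+\frac72c^2$ makes the left side larger than the right side, which gives (3).
\end{proof}

We write $C=C_m$. On $H_m$ we have $\Psi=\psi_mf+2R$, with $R\in\mathcal N$ central and self-adjoint.

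Write $H_m=\bigoplus N_\alpha\alpha$. We form a list in which each $\alpha$ appears $N_\alpha^2$ times, with weight
$$\eps_\alpha=\frac{d(\alpha)}{N_\alpha[m+1]}.$$
The list has $D=\dim\mathcal A\geq2$ entries, and $D$ is the same for $\bar X$. Sums over $\alpha$ always run over this list. Thus
$$\sum\eps_\alpha=1,\qquad\sum\eps_\alpha R(\alpha)=0,\qquad\sum\eps_\alpha R(\alpha)^2=\|R\|_2^2.$$
The unweighted sum will be important, and we put $h=-\sum R(\alpha)$.

For $0\leq k\leq m$ let $\xi_k=\eta_{X_k}\otimes1\in\Hom(X_m,W\otimes X_m)$, and let $\theta_k=\xi_k-\xi_{k-1}$. So $\theta_k$ is the derivation acting on the $k$-th strand.

Identify $P_m$ with $\Hom(1,X_{2m})$, and label the boundary regions by $\mathbb Z/2m$. Region $k$ follows the $k$-th output, and region $-k$ follows the $k$-th input. Let $\Psi_{a,b}$ be the self-adjoint operator on $P_m$ which applies $\Psi$ to the strands between the regions $a$ and $b$. Either arc gives the same operator, because $\psi(\bar\alpha)=\psi(\alpha)$.

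By naturality, $x\xi_k$ is obtained by applying $\eta$ to the first $2m-k$ strands of $x$. So polarization, using Definition \ref{def}(1,2), gives for $x,y\in P_m$:
\begin{align}
2\xi_k^*\xi_l&=(\Psi_{0,k}+\Psi_{0,l}-\Psi_{k,l})1,\label{pol1}\\
2\langle x\xi_k,\xi_ly\rangle&=\langle(\Psi_{0,-k}+\Psi_{0,l}-\Psi_{-k,l})x,y\rangle.\label{pol2}
\end{align}

If $a,b$ are at distance $j<m$, then $\Psi_{a,b}$ preserves $TL_m$ and equals $\psi_j$ on $\mathcal N$. For opposite regions, $\Psi_{-k,m-k}$ is the sum of such an operator, with $j=m$, and of $2L_k$. Here $L_k$ is multiplication by $R_\pm$ conjugated by the rotation $\rho^k$, and $\pm=(-1)^k$. In particular
$$L_kf=b_k\rho^k(R_\pm),\qquad\langle L_kf,f\rangle=0.$$

Choose isometries $V_1,\ldots,V_{N_\alpha}:\alpha\to H_m$ with orthogonal ranges. For $\xi\in\Hom(X_m,W\otimes X_m)$ put
$$\xi^\alpha=\frac1{N_\alpha}\sum_iV_i^*\xi V_i\in\Hom(\alpha,W\otimes\alpha).$$
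On this space we use the inner product given by the normalized trace. Then $\langle\xi^\alpha,\xi'^\alpha\rangle$ is the average of $\langle e\xi,\xi'e\rangle$ over the unit vectors $e=V_iV_j^*/\sqrt{d(\alpha)}$. The average squared length of the component of $e$ along $f$ is $\eps_\alpha$.

Let $\ell_k(\alpha)$ be the average of $\langle L_ke,e\rangle$. We have $\ell_0(\alpha)=R(\alpha)$, and $\ell_k=\ell_{m-k}$ by taking adjoints. The vectors $e$ form an orthonormal basis of $\mathcal A$, and the trace of $L_k$ on $\mathcal N$ can be computed after rotating. Hence
\begin{equation}\label{trace}
\sum_\alpha\ell_k(\alpha)=-h_\pm,\qquad\pm=(-1)^k.
\end{equation}
With $j(k,l)=\min(k+l,2m-k-l)$, the average of $\langle\Psi_{-k,l}e,e\rangle$ is
\begin{equation}\label{avg}
(1-\eps_\alpha)\psi_{j(k,l)}+\eps_\alpha\frac{\langle\Psi_{-k,l}f,f\rangle}{[m+1]}+2\delta_{k+l,m}\,\ell_k(\alpha).
\end{equation}

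\begin{lemma}\label{master}
Let $\xi=\sum s_k\xi_k$, with $s_k$ real and $\sum s_k=0$. Then
$$\|\xi^\alpha\|^2=\eps_\alpha G_1-(1-\eps_\alpha)G_0-\sum_ks_ks_{m-k}\ell_k(\alpha),$$
where $G_0=\frac12\sum s_ks_l\psi_{j(k,l)}$ and $G_1=\langle f\xi f,f\xi f\rangle/[m+1]$.
\end{lemma}

\begin{proof}
Combine \eqref{pol2} and \eqref{avg}. The terms $\Psi_{0,-k}$ and $\Psi_{0,l}$ cancel, because $\sum s_k=0$.
\end{proof}

\begin{proposition}\label{ineq}
Fix $\alpha$, and put $\eps=\eps_\alpha$ and $z=1+C+R(\alpha)$.
\begin{enumerate}
\item With $\kappa=2$ for $m=2$ and $\kappa=1$ for $m\geq3$, we have
$$(C+c)(\lambda\eps-1)-z-\kappa\ell_1(\alpha)=\tfrac12\|\theta_1^\alpha-\theta_m^\alpha\|^2\geq0.$$
\item Let $m\geq3$. Put $g=C_{m-1}/c-1$, and put $c'=c$ for $m=3$ and $c'=0$ for $m\geq4$. Then $\eps\geq c$, and for all $t\geq0$ we have
$$2t(1-t)z\leq(1+2tg)(\eps-c)+t^2(1+2c').$$
\end{enumerate}
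\end{proposition}

\begin{proof}
Let $1\leq k<m$. The $k+1$ strands of $f$ between the regions $-1$ and $k$ lie in $H_{k+1}\oplus H_{k-1}$. By the Jones-Wenzl recursion, and since the partial trace of $f$ is $\frac{[m+1]}{[m]}f_{m-1}$, the second component has relative squared length $\frac{[k][m+1]}{[k+1][m]}$. By Lemma \ref{rec}(1) we obtain
$$\langle\Psi_{-1,k}f,f\rangle/[m+1]=\psi_{k+1}-2\lambda C_{k+1}.$$
Now \eqref{pol2} and \eqref{avg} give
$$\langle\xi_1^\alpha,\xi_k^\alpha\rangle=C_{k+1}(\lambda\eps-1)-\delta_{k,m-1}\ell_1(\alpha).$$
For $k=m$, formula \eqref{pol2} gives directly
$$\langle\xi_1^\alpha,\xi_m^\alpha\rangle=\tfrac12(1+\psi(\alpha)-\psi_{m-1})=z.$$
The same computation at the opposite corner shows that $\|\theta_m^\alpha\|=\|\theta_1^\alpha\|$. Since $\theta_1=\xi_1$ and $\theta_m=\xi_m-\xi_{m-1}$, we get (1).

For (2), put $y=\|\xi_1^\alpha\|^2=c(\lambda\eps-1)$, so that $0\leq y\leq\eps-c$. Let $\zeta=\xi_1+\xi_m-\xi_{m-2}$. The above formulae give $\langle\xi_1^\alpha,\zeta^\alpha\rangle=z-gy$. By \eqref{pol1}, the operator $\zeta^*\zeta$ acts on $\alpha$ by the scalar
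$$\psi(\alpha)+\psi_1+\psi_2+\psi_{m-3}-\psi_{m-2}-\psi_{m-1}=1+2z+2c-2C_{m-2}.$$
Hence $\|\zeta^\alpha\|^2\leq1+2z+2c'$. The result follows by expanding $\|\xi_1^\alpha-t\zeta^\alpha\|^2\geq0$.
\end{proof}

The next inequality bounds $R$. Define $U_1,U_2:H_m\to W\otimes X_{m-2}$ as follows: $U_1$ is $\theta_1f$ with its first two output strands capped, and $U_2$ is $\theta_mf$ with its last two output strands capped.

\begin{proposition}\label{bound}
We have $U_2^*U_1=\rho(R_-)+\nu f$, with $\nu=(-1)^{m-1}\delta C/[m-1]$. Moreover:
\begin{enumerate}
\item If $m\geq3$, then $U_1^*U_1=U_2^*U_2=\delta cf$. Hence
$$\|\rho(R_\mp)+\nu f\|\leq\delta c,\qquad\|R_\pm\|_2^2\leq c(1+c).$$
\item If $m=2$, then $\iota^*\iota=\delta cf-\rho(R_-)$. Hence $\rho(R_\mp)\leq\delta cf$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T$ be the diagram with a cup on its first two outputs and a cap on its last two inputs. This is the identity diagram for the diameter joining the regions $1$ and $m+1$. For $x\in\mathcal A$, formula \eqref{pol2} gives
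$$2\langle U_1^*U_2,x\rangle=\langle(\Psi_{0,m}-\Psi_{1,m}-\Psi_{0,m+1}+\Psi_{1,m+1})T,x\rangle.$$
The first three operators preserve $\mathcal A$, which is orthogonal to $T$. So only the last one contributes, and $2U_1^*U_2$ is the compression by $f$ of a one-click rotation of $\Psi_-\in P_{m,-}$. Up to diagrams with at most $m-4$ through strands, we have
$$\Psi_-=\psi_{m-2}1+(\psi_m-\psi_{m-2})f+2R_-.$$
Compression by $f$ keeps only the identity among the Temperley-Lieb diagrams. Thus $\nu=(1+C_{m-1}+C)b_1$, and Lemma \ref{rec}(1) gives the stated value.

If $m\geq3$, then $\iota^*\iota$ and $\iota_-^*\iota_-$ are multiples of $f_2$, of trace $\delta$. So they equal $\delta cf_2$. Capping two adjacent strands kills the sum of the two corresponding $\theta_k$, and (1) follows. For the $L^2$ bound, note that $\rho(R_\mp)\perp f$. If $m=2$, then $U_1=\iota=-U_2$ and $\nu=-\delta c$, which gives (2).
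\end{proof}

We end with some notation for the case $D=2$. Write $f=p+q$, where $p$ has weight $\eps\leq1/2$, and put
$$\gamma=1-2\eps,\qquad\mu=\sqrt{\frac{\eps}{1-\eps}},\qquad S=-\mu^{-1}p+\mu q.$$
Then $\|S\|_2=1$ and $\|S\|=\mu^{-1}$. The space $\mathcal N$ is spanned by $S$, so $\rho(S_\mp)$ is a unimodular multiple of $S_\pm$. Write $R=rS$ and $v=r/\mu=-R(p)$. Then
$$h=r(\mu^{-1}-\mu)=\frac{2\gamma v}{1+\gamma},\qquad(1-\eps)h=\gamma v.$$
Expanding $p$ along $f$ and $S$ gives, with $\pm=(-1)^k$,
\begin{equation}\label{ell}
\ell_k(p)=-(1-\eps)h_\pm+2\eps b_k\,\mathrm{Re}\big(\rho^k(R_\pm)(p)\big),\qquad|\rho^k(R_\pm)(p)|=\frac{|r_\pm|}{\mu}.
\end{equation}
Here $x(p)$ denotes the eigenvalue of $x\in\mathcal A$ on $p$.

\section{The supertransitive case}

In this section we assume that $m\geq3$. We show in turn that $D=2$, that $m=3$, and that $\eta$ is closed.

\begin{lemma}\label{seventh}
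Every weight $\eps_\alpha$ is larger than $1/7$.
\end{lemma}

\begin{proof}
Assume that $\eps=\eps_\alpha\leq1/7$. By Proposition \ref{ineq}(2) we have $c\leq\eps$, so we can write $\eps=c+w^2$ with $w\geq0$. Taking $t=w/(1+w)$ there, or $t\to0$ when $w=0$, we get
$$z\leq w+w^2+\tfrac12w^3+E,\qquad E=wc'+w^2(1+w)g.$$

We claim that $E-(C-c)\leq w^2/4$. If $m=3$, then $g=0$, and the left side is at most $wc-2c^2\leq w^2/8$. If $m\geq4$, then $c'=0$ and $C-c\geq cg$, and $0\leq g\leq\frac72c$ by Lemma \ref{rec}(3). Since $1+w\leq1.4$, the left side is at most
$$g(1.4w^2-c)\leq\tfrac72(0.7w^2)^2\leq w^2/4.$$

Next, $R$ has mean zero, so $\eps R(\alpha)^2\leq(1-\eps)\|R\|_2^2$. Proposition \ref{bound}(1) then gives
$$\eps R(\alpha)^2\leq c(1+c)(1-\eps)\leq c(1-w^2).$$
For $A,B\in[0,1]$ we have $\sqrt{AB}\leq\frac12(A+B)-\frac18(A-B)^2$. Since $\eps^{-1}-1\geq6$, we obtain
$$-R(\alpha)\leq\sqrt{(1-w^2/\eps)(1-w^2)}\leq1-\frac{w^2}{2\eps}-\frac{w^2}2-\frac92w^4.$$
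Inserting these three estimates into $1+C=z-R(\alpha)$, we get
$$\eps+\frac{w^2}{2\eps}+\frac92w^4\leq w+\frac74w^2+\frac12w^3.$$

This is false for $w=0$. For $0<w\leq0.21$, the left side is at least $\sqrt2\,w$ and the right side is at most $1.39w$. For $w>0.21$, the function $\eps+w^2/(2\eps)$ is decreasing on $(0,1/7]$. So the left side minus the right side is at least
$$\tfrac74\left(w-\tfrac27\right)^2+\tfrac12w^3(9w-1)>0.$$
In each case we have a contradiction.
\end{proof}

\begin{proposition}\label{two}
We have $D=2$.
\end{proposition}

\begin{proof}
Summing Proposition \ref{ineq}(1) over the list and using \eqref{trace}, we get
\begin{equation}\label{sum}
h_++h_-\geq D(1+2C+c)-(C+c)\lambda.
\end{equation}
We have $c\lambda\leq1$. By Lemma \ref{rec}(1) we also have $C\lambda\leq C\delta[m]/[m-1]\leq1+2C$. So, after exchanging $X$ and $\bar X$ if necessary,
$$2h\geq D(1+2C+c)-2-2C.$$
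On the other hand $-h=\sum\eps_\alpha R(\alpha)(\eps_\alpha^{-1}-D)$, so Cauchy-Schwarz gives
$$h^2\leq c(1+c)\Big(\sum\eps_\alpha^{-1}-D^2\Big).$$

If $D\geq4$, then $h\geq1+5c$, and the last factor is at most $7D-D^2\leq12$. This is impossible, because $(1+5c)^2>12c(1+c)$.

If $D=3$, then $h\geq\frac12+\frac72c+4c^2$. By convexity the last factor is at most $7+7+\frac75-9=6.4$. Hence $0.25-2.9c+9.85c^2\leq0$, which is impossible because the discriminant is negative.
\end{proof}

\begin{proposition}\label{three}
We have $m=3$.
\end{proposition}

\begin{proof}
Assume that $m\geq4$. Then $|\nu|\leq\delta cC$, so Proposition \ref{bound}(1) gives $|r_\mp|/\mu_\pm\leq\delta c(1+C)$. Multiply these two inequalities. After exchanging $X$ and $\bar X$ if necessary, we get
\begin{equation}\label{upper}
v^2\leq c(1+c)(1+C)^2.
\end{equation}

We apply Lemma \ref{master} to $\xi=\xi_2-\xi_0+\xi_{m-2}-\xi_m$. The last term there is $2R(\alpha)+\tau\ell_2(\alpha)$, with $\tau=4$ for $m=4$ and $\tau=2$ for $m\geq5$. Put $\Gamma=C+C_{m-1}$. We have
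$$G_0=2\psi_m-2\psi_{m-2}-2\psi_2+\psi_4=4+4\Gamma+2(C_3+C_4)-2c.$$
By \eqref{pol1}, the normalized squared norm of $\xi f$ is
$$2\psi_2-(\psi_m-2\psi_{m-2}+\psi_{m-4}).$$
This is an upper bound for $G_1$, and it is at most $2\psi_2=4+4c$.

For $m=4$ it equals $4+6c-2\Gamma$, and we can improve the bound. Let $e_2$ be the Jones projection on the two middle strands. Then $e_2\xi f=2e_2\theta_2f$, which has normalized squared norm $4c$ because $\iota_-^*\iota_-=\delta cf_2$. This part is removed by $f$, so $G_1\leq4+2c-2\Gamma$.

Therefore $G_0-G_1\geq2\Delta$, where
$$\Delta=2(2\Gamma-c)\ \text{ if }m=4,\qquad\Delta=2\Gamma-c\ \text{ if }m\geq5.$$

Summing Lemma \ref{master} over $p,q$ gives $2\Delta\leq(2+\tau)h$, that is,
$$\Delta(1+\gamma)\leq(2+\tau)\gamma v.$$
In particular $\gamma,v>0$. Now apply Lemma \ref{master} to $p$ alone. Using $G_1\leq G_0$, formula \eqref{ell} and $|b_2|\leq1/6$, we get
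$$\gamma G_0\leq\big(2+\tau\gamma+\tau(1-\gamma)/6\big)v.$$
The bracket is at most $3(1+\gamma)$ for $\tau=4$, and at most $\frac73(1+\gamma)$ for $\tau=2$. Multiplying the last two inequalities, we obtain in both cases
$$v^2\geq\tfrac3{28}(2\Gamma-c)G_0\geq\tfrac37(2C+c+4c^2)(1+C).$$

This contradicts \eqref{upper}, provided that
$$\tfrac37(2C+c+4c^2)>c(1+c)(1+C).$$
The difference of the two sides increases with $C$, so it is enough to take $C=c+2c^2$. The inequality then reads $\frac97+\frac{24}7c>1+2c+3c^2+2c^3$, and this holds for $c\leq1/3$.
\end{proof}

\begin{theorem}\label{closedA}
If $m\geq3$, then $\eta$ is closed.
\end{theorem}

\begin{proof}
We know that $m=3$ and $D=2$. Conjugation identifies the summands of $H_3$ for $X$ with those for $\bar X$, so $\eps$, $h$ and $|r|$ are the same for both. We have
$$\nu=C,\qquad b_1=c,\qquad(C+c)\lambda=2+2c,\qquad C(1-c)=c(1+c).$$

Put $w=v-C$. Inequality \eqref{sum} reads $h\geq2C$, that is, $\gamma w\geq C$. Proposition \ref{bound}(1) gives $w\leq\delta c$. Finally, Proposition \ref{ineq}(1) for $p$, together with \eqref{ell}, gives
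$$2C+(1+c)\gamma\leq\big(1+\gamma+c(1-\gamma)\big)v.$$
In terms of $w$, this last inequality reads
$$\gamma(1-c)(1+c-w)\leq(1+c)w-C(1-c).$$
We have $w\leq\delta c<1+c$, so we may replace $\gamma$ by its lower bound $C/w$. This gives $w^2\geq C(1-c)=\delta^2c^2$. Hence $w=\delta c$ and $\gamma=C/w$, and so
$$R(p)=-(\delta c+C),\qquad R(q)=\delta c-C>0.$$

The operator $U_2^*U_1$ has the form $\omega R+Cf$ with $|\omega|=1$, and its norm is at most $\delta c$. Evaluation on $p$ forces $\omega=1$. So $U_2^*U_1=\delta c(q-p)$. Together with $U_i^*U_i=\delta cf$, this gives $U_2=U_1(q-p)$.

Now $U_1=(\iota\otimes1)f$ and $U_2=-\beta_X(1\otimes\iota_-)f$. Therefore $\beta_X(1\otimes\iota_-)$ maps $H_3$ into $W_0'\otimes X$. The rest of $X_3$ is spanned by the images of two cups. On the right cup this morphism vanishes. On the left cup it equals $-\eta_X$, which takes values in $W_0'\otimes X$. The same argument applies to $\bar X$.
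\end{proof}

\section{The depth two case}

In this section we assume that $m=2$, and that the hypothesis of Theorem B holds. Here $C=c$ and $\lambda=1/c$, so Proposition \ref{ineq}(1) reads
\begin{equation}\label{m2}
2\eps_\alpha-1-3c\geq R(\alpha)+2\ell_1(\alpha).
\end{equation}

\begin{lemma}\label{big}
All the weights, for $X$ and for $\bar X$, are larger than $0.35$. In particular $D=2$ and $\delta>10$.
\end{lemma}

\begin{proof}
Let $\eps_0$ be the smallest normalized trace of a minimal projection of $\mathcal A_+$ or $\mathcal A_-$. By hypothesis $\eps_0\geq5\delta c$. The element $\delta cf-\rho(R_\mp)$ is positive with normalized trace $\delta c$, so its operator norm is at most $\delta c/\eps_0$. It follows that
$$\|R_\pm\|_2^2\leq\delta^2c^2\,\frac{1-\eps_0}{\eps_0}.$$
Since $R_\pm$ has trace zero, we deduce that
$$M:=\max\|R_\pm\|\leq\delta c\,\frac{1-\eps_0}{\eps_0}\leq\frac{1-\eps_0}5.$$

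Let $\eps=\eps_\alpha\leq\eps_0$ be the smallest weight. Since $b_1=-1/\delta$, we have $|\ell_1(\alpha)|\leq M(1-\eps+\eps/\delta^2)$. So \eqref{m2} gives $1-2\eps\leq M(3-2\eps)$, and hence
$$5(1-2\eps)\leq(1-\eps)(3-2\eps).$$
This forces $\eps>0.35$. Finally, $5\delta c\leq1/2$ gives $\delta>10$.
\end{proof}

\begin{theorem}\label{closedB}
We have $X\otimes\bar X=1\oplus A\oplus B$, with $A,B$ simple and self-dual, and with $A$ the support of $\iota$. Let $\sigma$ be $-1$ on $A$ and $1$ on $1\oplus B$. Then $\theta_2=\sigma\theta_1\sigma$, and $\eta$ is closed.
\end{theorem}

\begin{proof}
We have $1\leq\mu_\pm^{-2}<13/7$. Put $a_\pm=\mu_\pm^{-1}-\mu_\pm$, so that $h_\pm=r_\pm a_\pm$. Summing \eqref{m2} gives
\begin{equation}\label{hh}
h_++2h_-\geq6c,\qquad h_-+2h_+\geq6c.
\end{equation}
So $R_+,R_-$ are not both zero. Their rotations are self-adjoint by Proposition \ref{bound}(2), so $\rho(S_\mp)=\omega S_\pm$ with $\omega\in\{1,-1\}$. That proposition now reads
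\begin{equation}\label{rr}
\omega r_\mp S_\pm\leq\delta cf.
\end{equation}
Apply \eqref{m2} to $p$, use \eqref{ell}, and multiply by $\mu_++\mu_+^{-1}$. This gives
\begin{equation}\label{star}
a_++3c(\mu_++\mu_+^{-1})\leq r_+(1+\mu_+^{-2})+r_-\Big(\frac{2a_-}{\mu_+}-\frac{4\omega}\delta\Big).
\end{equation}

We first show that $r_\pm>0$. By \eqref{rr} we have $r_\pm^2\leq\frac{13}7\delta^2c^2$, so $4|r_-|/\delta<6c$. If $r_-\leq0$, then \eqref{hh} gives $h_+\geq6c$, while \eqref{star} gives $a_+\leq\frac{20}7r_+$. Then $h_+\leq\frac{260}{49}c(1+c)<6c$, a contradiction. The same applies to $r_+$.

By symmetry we may assume that $\mu_+\leq\mu_-$. Put $x=\mu_+^{-2}$.

\smallskip
\emph{Case $\omega=1$.} Here \eqref{rr} says that $r_\mp\leq\delta c/\mu_\pm$. Suppose that $x>1+2/\delta$. Then the last bracket in \eqref{star} is at most the positive number $2(x-1)-4/\delta$. Replacing $r_\pm$ by the upper bound $\delta c/\mu_+$ and simplifying, we get
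$$(\delta x-\delta-2)(3x-\delta+2)\geq0.$$
The first factor is positive and the second is negative, a contradiction. So $x\leq1+2/\delta$, and
$$h_\pm\leq\delta c\,a_+/\mu_+=\delta c(x-1)\leq2c.$$
By \eqref{hh} equality holds throughout. Thus $\mu_+=\mu_-<1$ and $r_\pm=\delta c/\mu_\pm$.

\smallskip
\emph{Case $\omega=-1$.} Here \eqref{rr} says that $r_\mp\leq\delta c\mu_\pm$. So the right side of \eqref{star} is at most
$$\delta c\big(\mu_-(1+x)+2a_-+4\mu_+/\delta\big).$$
This decreases with $\mu_-$, because $x<2$, so we may replace $\mu_-$ by $\mu_+$. Simplifying, we get $x(\delta-1)(\delta-2)\leq\delta(\delta-1)$. Hence $\mu_\pm^2\geq1-2/\delta$. Now
$$h_++h_-\leq\delta c\Big(\frac{\mu_-}{\mu_+}+\frac{\mu_+}{\mu_-}-2\mu_+\mu_-\Big).$$
On our range the bracket is strictly decreasing in each variable, so $h_++h_-\leq4c$. By \eqref{hh} equality holds throughout. Thus $\mu_+=\mu_-<1$ and $r_\pm=\delta c\mu_\pm$.

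\smallskip
In both cases $h_\pm=2c$, so \eqref{m2} is an equality for each summand. Also, in both cases $\iota^*\iota=\delta cf-\rho(R_-)$ vanishes on one of the two summands. Call it $B$, and call the other one $A$. They have different dimensions, so they are self-dual.

We now compare the blocks of $\theta_1$ and $\theta_2$ with respect to $1\oplus A\oplus B$. The off-diagonal blocks are opposite, since $\theta_1+\theta_2$ is natural. The diagonal blocks at $A$ and $B$ agree, by equality in Proposition \ref{ineq}(1). The block at $1$ and the blocks between $1$ and $B$ vanish, because $\iota$ vanishes on $1\oplus B$. This proves that $\theta_2=\sigma\theta_1\sigma$.

In particular $\theta_2$ takes values in $W_0'\otimes X\otimes\bar X$. Bending the last strand, we see that $\beta_X(1\otimes\iota_-)$ takes values in $W_0'\otimes X$. The same argument applies to $\bar X$.
\end{proof}

\section{The main results}

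It remains to turn a closed derivation into a compact group.

\begin{proposition}\label{symm}
If $\eta$ is closed, then the full tensor subcategory of $\mathcal C_0$ generated by $W_0'$ has a unitary symmetric braiding.
\end{proposition}

\begin{proof}
Comparing dimensions, the two inclusions in the definition of a closed derivation are equalities. So $\beta$ and $\eta$ restrict to $W'$, and we may assume that $W=W'$.

Now $\beta_X$ and $\eta_X$ are morphisms of $\mathcal C$. Naturality of $\eta$ with respect to $\beta_X$, and of $\beta$ with respect to $\eta_X$, gives
\begin{gather*}
(1\otimes\beta_X)\eta_{X\otimes W}=\eta_{W\otimes X}\beta_X,\\
(\beta_W\otimes1)(1\otimes\beta_X)(\eta_X\otimes1)=(1\otimes\eta_X)\beta_X.
\end{gather*}
Expand the first identity by Definition \ref{def}(1), and insert the second one. With $T=\beta_{W_0}^{-1}-\beta_{W_0}$ we obtain
$$(T\otimes1)(1\otimes\eta_X)=\eta_{W_0}\otimes1-(1\otimes\beta_X)(\beta_X\otimes1)(1\otimes\eta_{W_1})\beta_X^{-1}.$$

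The left side has zero partial trace over $X$, so it is orthogonal to $\eta_{W_0}\otimes1$. By Cauchy-Schwarz, $\Tr(\Psi_{W_0})\leq\Tr(\Psi_{W_1})$. The same argument for $\bar X$ gives the reverse inequality. So the two terms on the right have the same $L^2$ norm, and their difference is orthogonal to the first of them. Hence the difference vanishes. This means that $T(1\otimes\iota)=0$. Since $\iota$ is onto $W_0$, we get $\beta_{W_0}^2=1$.

Iterating $\beta$ gives unitaries $Y\otimes Y'\to Y'\otimes Y$ for tensor powers $Y,Y'$ of $W_0$, and these are natural in $Y$. Since $\beta_{W_0}^2=1$, they are inverse to the unitaries obtained by exchanging $Y$ and $Y'$. So they are natural in $Y'$ as well, and they form a symmetric braiding.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Assume that $\mathcal P\neq TL$ does not have property (T). Then $\mathcal P$ has infinite depth, so $\delta\geq2$. Proposition \ref{exist} gives a harmonic derivation, which is closed by Theorem \ref{closedA} or Theorem \ref{closedB}.

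We claim that the Q-system $Q=X\otimes\bar X$ has no subsystem other than $1$ and $Q$. This is clear if $m\geq3$. If $m=2$, such a subsystem would be $1\oplus A$ or $1\oplus B$, of dimension larger than $\delta^2/3$ by Lemma \ref{big}. It would give a factorization $X=Y\otimes Y'$ with $1<d(Y')^2<3$. Then $\bar X\otimes X\supset\bar Y'\otimes Y'$ would have a nontrivial summand of dimension less than $2$, contrary to the hypothesis.

It follows that the self-dual simple object $W_0'$ generates $\mathcal C_0$. Indeed, it is $H_2$ if $m\geq3$. If $m=2$ it is $A$, and $B\subset A\otimes A$ because $1\oplus A$ is not a subsystem.

By Proposition \ref{symm} and the Doplicher-Roberts theorem \cite{dro}, we have $\mathcal C_0\simeq\Rep(K)$ as $C^*$-tensor categories, for some compact group $K$. Under this equivalence $Q$ becomes a finite dimensional $C^*$-algebra with a faithful ergodic action of $K$, and with no invariant unital $*$-subalgebra other than $\mathbb C$ and $Q$.

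The group $K$ is infinite, so $Q$ is not commutative. Its center is therefore $\mathbb C$. Thus $Q=M_n(\mathbb C)$ with $n=\delta$, and $K\subset PU_n$. The pair $(\mathcal C_0,Q)$ determines $\mathcal P$, so $\mathcal P$ is the invariant of the preimage of $K$ in $U_n$. Let $0\neq\mathfrak k\subset\mathfrak{su}_n$ be the Lie algebra of $K$.

If $m\geq3$, then $\mathfrak{sl}_n$ is an irreducible representation of $K$. So $\mathfrak k=\mathfrak{su}_n$ and $K=PU_n$.

If $m=2$, we apply Theorem \ref{closedB} again, this time to the harmonic derivation given by the action of $\mathfrak k$. On $Q=M_n(\mathbb C)$, the maps $\theta_1$ and $-\theta_2$ are then given by left and right multiplication by $\mathfrak k$, and $A=\mathfrak k_{\mathbb C}$. So the identity $\theta_2=\sigma\theta_1\sigma$ reads
$$\sigma(ty)=-\sigma(y)t=\sigma(y)\sigma(t),\qquad t\in\mathfrak k,\ y\in M_n(\mathbb C).$$
The algebra generated by $\mathfrak k$ is invariant, so it is $M_n(\mathbb C)$. Hence $\sigma$ is an involutive $*$-antiautomorphism. Up to unitary conjugation it is the transpose or the symplectic transpose, and its $(-1)$-eigenspace $\mathfrak k_{\mathbb C}$ is $\mathfrak{so}_n$ or $\mathfrak{sp}_n$. Since $K$ commutes with $\sigma$, it is $PSO_n$, $PO_n$ or $PSp_n$.
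\end{proof}

We now record the consequences announced in the introduction.

\begin{theorem}
Let $\mathcal P$ be a $2$-supertransitive standard invariant.
\begin{enumerate}
\item If $\mathcal P\neq TL$ and the index is not the square of an integer, then $\mathcal P$ has property (T).
\item If $\mathcal P$ is amenable and has infinite depth, then $\mathcal P\simeq\mathcal P(U_n)$ for some $n\geq2$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is immediate from Theorem A. For the second, amenability and property (T) together imply finite depth \cite{pop}. Moreover, $TL$ is amenable of infinite depth only at $\delta=2$, where it equals $\mathcal P(U_2)$.
\end{proof}

As an example, take the fundamental representation of $SU_q(n)$, with $n\geq3$ and $0<q<1$. Its invariant is $2$-supertransitive and is not $TL$. Its box spaces have the same dimensions as those of $\mathcal P(U_n)$, while $\delta>n$. So it has property (T). This recovers the type A case of Arano's theorem \cite{ar2}, without using the unitary dual of the Drinfeld double.

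\begin{theorem}\label{qg}
Let $G\subset U_n^+$ be a compact quantum group whose fundamental representation $u$ is irreducible. Assume that $\dim\End(u\otimes\bar u)=2$, or that all nontrivial summands of $u\otimes\bar u$ and $\bar u\otimes u$ have dimension at least $5n$. Then one of the following holds:
\begin{enumerate}
\item The discrete dual of $PG$ has Kazhdan's property (T).
\item $PG=PU_n^+$.
\item $PG$ is a $2$-cocycle twist of $PU_n$, $PO_n$, $PSO_n$ or $PSp_n$.
\end{enumerate}
If $PG$ has an infinite compact group as a closed subgroup, then (1) does not occur.
\end{theorem}

\begin{proof}
Apply Theorems A and B to $X=u$. Since $PG$ is of Kac type, property (T) for $\Rep(PG)$ is equivalent to property (T) for its dual \cite{pva}, \cite{ar1}. If $\mathcal P=TL$, we get (2) by Tannakian duality. In the remaining cases $PG$ is monoidally equivalent to one of the listed groups. The equivalence preserves dimensions, so it is given by a $2$-cocycle \cite{bdv}.

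Finally, an infinite compact subgroup gives nontrivial characters of the Hopf algebra of $PG$ which converge to the counit. This excludes (1).
\end{proof}

For classical $G$, case (1) means that $PG$ is finite, and we recover Larsen's alternative.

Maximality statements now follow by counting dimensions. Let $O_n\subset G\subset O_n^+$ with $G\neq O_n$. The flip is not an intertwiner of $G$, so its invariant is $2$-supertransitive, and it does not have property (T). By Theorem A it is either $TL$ or isomorphic to $\mathcal P(U_n)$, which is the invariant of $O_n^*$ by \cite{bve}. Since $-1\in G$, the spaces $P_k$ determine $G$. So either $G=O_n^+$, or the intertwiner spaces of $G$ have the same dimensions as those of $O_n^*$. In the latter case $G=O_n^*$ as soon as one of the two contains the other. This gives the theorem of \cite{bbcc}, together with its counterpart for $O_n^*\subset O_n^+$.

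\end{document}
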